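\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\FT}{\mathcal F}
\newcommand{\bG}{\mathbf G}
\newcommand{\bL}{\mathbf L}
\newcommand{\bT}{\mathbf T}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\ep}{\epsilon}
\newcommand{\al}{\alpha}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Mat}{Mat}

\begin{document}

\title{An almost linear Fourier transform on finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct, for every finite group $G$, a Fourier transform which is
computed to $\beta$ bits by Boolean circuits of size
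$|G|^{1+\ep}\beta^{O(1)}$. It writes an irreducible representation of
degree $d$ in a tight frame of $(1+o(1))d$ vectors, and it turns
convolution into matrix multiplication. The bound does not involve the
exponent $\omega$ of matrix multiplication. It follows that convolution
with class functions has circuits of almost linear size on all finite
groups. With orthonormal bases in place of frames we obtain the
exponent $3/2-1/\omega\le 19/18$, where the best known exponent was
$\omega/2$.
\end{abstract}

\maketitle

\section{Introduction}

The Fourier transform of a finite group $G$ sends an element $f$ of the
group algebra $\C[G]$ to the operators $\pi(f)$, where $\pi$ runs over
the irreducible representations. It has $|G|$ inputs and $|G|$ outputs,
and for abelian $G$ it takes $O(|G|\log|G|)$ operations. Since the work
of T. Beth \cite{Be} and M. Clausen \cite{Cl}, a central problem has
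been whether all finite groups have a transform of exponent one, that
is, of complexity $|G|^{1+\ep}$ for every $\ep>0$.

This is known for supersolvable groups \cite{Ba} and for symmetric and
alternating groups \cite{Cl}. A recent preprint \cite{QL} treats
solvable groups and $SL_2(\F_q)$. C. Hsu and C. Umans \cite{HU} obtained
the exponent $\omega/2$ for groups of Lie type, where $\omega$ is the
exponent of matrix multiplication, and Umans \cite{U} extended this to
all finite groups. The bound $\omega\le 9/4$ of \cite{O} makes this
exponent at most $9/8$, but it equals one only if $\omega=2$. Both
\cite{HU} and \cite{U} ask whether the dependence on $\omega$ can be
removed. The groups $E_8(q)$ show the difficulty. Their proper subgroups
have index at least a fixed power of the order, so the usual recursion
along a chain of subgroups is too expensive.

In this paper we remove the dependence on $\omega$ for all finite
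groups, in the following form. If $\pi$ has degree $d_\pi$, we choose an
isometry $J_\pi$ from its space to $\C^{m_\pi}$, with
$m_\pi=(1+o(1))d_\pi$, in such a way that the embedding of algebras
\begin{equation}\label{intro}
\C[G]\longrightarrow\bigoplus_\pi\Mat_{m_\pi}(\C),\qquad
f\mapsto\big(J_\pi\,\pi(f)\,J_\pi^*\big)_\pi ,
\end{equation}
and its left inverse have Boolean circuits of almost linear size. As a
consequence, convolution with class functions has almost linear
circuits, and so does the projection onto any sum of isotypic components
of $\C[G]$. We also show that one can take $m_\pi=d_\pi$ with the
exponent $3/2-1/\omega$. This is at most $19/18$, and is smaller than
$\omega/2$ whenever $\omega>2$.

These results fall short of the strictest form of the problem in two
ways. We do not reach exponent one with $m_\pi=d_\pi$. And we count bit
operations, whereas the papers cited above count arithmetic operations
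over $\C$. Part of our computation is $p$-adic, and it does not give an
arithmetic circuit over $\C$. As is usual in the subject, the circuits
are non-uniform. As in \cite{Ba,Cl}, we are free to choose the
coordinates on each representation.

\medskip

The main case is that of groups of Lie type of bounded rank, and the
point of our construction is that it needs no model of their
representations. We take the frame vectors to be pseudorandom
combinations of translates of a few vectors, which are singled out by a
large unipotent subgroup. By Deligne--Lusztig theory, the transform is
then built from abelian Fourier transforms and from matrices whose
entries count solutions of polynomial equations over a finite field. We
apply such matrices quickly by adapting the $p$-adic point counting
method of D. Harvey \cite{Ha}, in which these counts are governed by
differential equations. Clifford theory and the classification of finite
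simple groups then give the general case.

\medskip

We state the results in Section \ref{results}, and collect some lemmas
on frames in Section \ref{frames}. Section \ref{counting} deals with the
matrices that count solutions. In Sections \ref{unipotent} and
\ref{characters} we prove what we need about the characters of unipotent
and reductive groups. The transform is constructed for groups of bounded
rank in Section \ref{bounded}, for the other simple groups in Section
\ref{other}, and for all groups in Section \ref{clifford}. In Section
\ref{shorten} we shorten the frames and finish the proofs.

\section{The transform}\label{results}

A Boolean circuit of fan-in two computes a linear map $T$ to precision
$\beta$ if, given a vector $x$ whose coordinates lie in
$2^{-\beta}\Z[i]$ and have absolute value at most $1$, it returns the
coordinates of $Tx$ with error at most $2^{-\beta}$. All our maps will
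have dimensions and norms $|G|^{O(1)}$, where $G$ is the group under
consideration. We say that $T$ has {\em cost} $S$ if its source and
target have dimension $O(S)$, and both $T$ and $T^*$ are computed to any
precision $\beta\ge\log|G|$ by circuits of size $O(S\beta^{O(1)})$.

Costs add under sums and compositions of boundedly many maps, or of
$|G|^{O(1)}$ contractions, since $O(\beta)$ extra bits absorb the
rounding errors. Powers of $\log|G|$ in a cost may be ignored. A matrix
with $S$ non-zero entries, rows and columns has cost $S$. The Fourier
transform of an abelian group $A$ has cost $|A|$.

Let $V_\pi$ be the space of the irreducible unitary representation
$\pi$. A {\em frame} for $G$ is a family of isometries
$J_\pi:V_\pi\to\C^{m_\pi}$. We normalize \eqref{intro} by
$$
\FT_J(f)=\Big(\sqrt{d_\pi/|G|}\;J_\pi\,\pi(f)\,J_\pi^*\Big)_\pi .
$$
This is an isometry, so $\FT_J^*$ is the inverse transform. In the
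following statements $G$ is any finite group, and the implied constants
depend only on $\ep>0$.

\begin{thm}\label{main}
For every $0<\eta\le1$ there is a frame for $G$ with
$m_\pi\le(1+\eta)d_\pi$ such that $\FT_J$ has cost $|G|^{1+\ep}/\eta$.
\end{thm}

In particular, $\eta=|G|^{-\ep}$ gives the cost $|G|^{1+2\ep}$.

\begin{thm}\label{basis}
There are orthonormal bases of the spaces $V_\pi$ in which the Fourier
transform has cost $|G|^{3/2-1/\omega+\ep}$.
\end{thm}

The map \eqref{intro} is multiplicative. It sends a central element to
scalar multiples of the matrices $J_\pi J_\pi^*$, and the scalars can be
read from the traces. Theorem \ref{main} therefore has the following
consequence, in which frames do not appear.

\begin{cor}
Let $\beta\ge\log|G|$. The product of two elements of $\Z[G]$ with
$\beta$-bit coefficients is computed by a circuit of size
$O(|G|^\ep\beta^{O(1)}\sum_\pi d_\pi^\omega)$. If one factor is central,
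size $O(|G|^{1+\ep}\beta^{O(1)})$ suffices.
\end{cor}

\section{Operations on frames}\label{frames}

The {\em polar part} of a linear map is obtained by replacing its
non-zero singular values by $1$.

\begin{lem}\label{polar}
If $T$ has cost $S$ and its non-zero singular values lie in
$[1/\kappa,1]$, with $\kappa\le|G|^{O(1)}$, then its polar part has cost
$\kappa S$.
\end{lem}

\begin{proof}
There is an odd polynomial of degree $O(\kappa\beta)$ which is bounded
by $1$ on $[-1,1]$ and is within $2^{-\beta}$ of $1$ on $[1/\kappa,1]$
(\cite{GSLW}, Lemma 25). Its Chebyshev coefficients are at most $2$ in
absolute value. Apply it to the Hermitian matrix with off-diagonal
blocks $T$ and $T^*$, using the Chebyshev recurrence. A rounding error
is propagated by Chebyshev polynomials of the second kind, so it grows
at most linearly with the degree.
\end{proof}

\begin{lem}\label{sparse}
Let $J:V\to\C^m$ be injective, with singular values between a positive
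constant and $1$, and let $0<\eta\le1$. There is a matrix $\Sigma$ with
$\lceil(1+\eta)\dim V\rceil$ rows, each having at most one non-zero
entry, of size $O(\sqrt m)$, such that the singular values of $\Sigma J$
lie in $[c\eta,1]$. Here $c>0$ is a constant.
\end{lem}

\begin{proof}
Delete the rows of $J$ of norm less than $c'/\sqrt m$. For small $c'$
the singular values remain bounded below. Now use the theorem of Batson,
Spielman and Srivastava \cite{BSS}, in its complex form (\cite{BSU},
Theorem 3.1): for $b>1$, one can select and rescale at most
$\lceil b\dim V\rceil$ rows of an isometry so that the result has
condition number at most $(\sqrt b+1)/(\sqrt b-1)$. Apply this to the
polar part of what remains of $J$, and scale so that $\|\Sigma J\|=1$.
This bounds the entries of $\Sigma$.
\end{proof}

The transform $\FT_J\FT_J^*$ multiplies by a projection on both sides.
The next lemma allows us to multiply on one side only. Taking adjoint
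matrices gives the same statement on the other side.

\begin{lem}\label{one side}
Let $B_i\in\Mat_{m_i}(\C)$ be partial isometries, and let $\Pi_i$ be
orthogonal projections of rank at least $m_i/K$. If
$(X_i)\mapsto(B_iX_i\Pi_i)$ has cost $S$, then $(X_i)\mapsto(B_iX_i)$
has cost $KS$.
\end{lem}

\begin{proof}
We omit the index $i$. Let $D$ be a random element of an irreducible
finite group of monomial matrices. The mean of $D\Pi D^*$ is a scalar
$\ge1/K$. By the matrix Chernoff bound \cite{Tr}, there are
$O(K\log|G|)$ such matrices $D_j$ for which $P=\sum D_j\Pi D_j^*$ has
condition number at most $3$. The map
$X\mapsto\sum B(XD_j)\Pi D_j^*=BXP$ has cost $KS$, and its polar part is
$X\mapsto BX$. Rescale each block and apply Lemma \ref{polar}.
\end{proof}

\section{Counting kernels}\label{counting}

In Sections \ref{counting}--\ref{bounded} we work along a sequence of
finite fields $\F$ of order $q=p^k\to\infty$, and $|G|$ is comparable to
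a fixed power of $q$. The word ``bounded'' and the symbols $O$, $o$,
$\ll$, $\asymp$ refer to this sequence. We pass to subsequences freely,
so bounded integers may be taken to be constant. We assume that either
$k=1$ (Case I) or $k\to\infty$ (Case II). In Case II we have
$p=q^{o(1)}$.

Fix an automorphism $\sigma$ of $\F$. If $p\to\infty$ it is the
identity. If $p$ is constant it is $x\mapsto x^p$, or else
$x\mapsto x^{p^{k'}}$ with $k=2k'-1$. The last choice, for which
$\sigma^2(x)=x^p$, is needed for the Suzuki and Ree groups. A {\em low
monomial} is a product of boundedly many factors $\sigma^i(x_j)$ with
$|i|$ bounded. A {\em polynomial function} is an $\F$-linear combination
of low monomials in boundedly many variables. A {\em zero set} is the
set of common zeros of boundedly many polynomial functions.

A {\em counting function} is a function
$$
x\mapsto\#\{z\in\F^e:\ P_1(x,z)=\dots=P_l(x,z)=0\},
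$$
where $e$ and $l$ are bounded and the $P_i$ are polynomial functions. In
Case II we also allow the $P_i$ to have degree $p^{O(1)}$. A complex
function is {\em definable} if it is a linear combination of $O(1)$
counting functions in Case I, or of $p^{O(1)}$ in Case II, with
coefficients of size $q^{O(1)}$. Definable functions are closed under
sums, products, polynomial substitutions, and summation over some of the
variables.

\begin{prop}\label{kernel}
Let $X$ and $Y$ be zero sets with $O(q^d)$ elements, where $d\ge1$ is an
integer, and let $K$ be definable. Then the map
$f\mapsto\sum_{x\in X}K(x,\cdot)f(x)$ from $\C^X$ to $\C^Y$ has cost
$q^{d+o(1)}$.
\end{prop}

The proof occupies the rest of this section. The expression of point
counts by coefficients of powers of a lift, and the recurrence which
deforms a Fermat polynomial, are adapted from Harvey \cite{Ha}. In Case
II we use Dwork's operator, as in \cite{LW,Ha}. The way in which we
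merge the recurrences follows the treatment of matrices of bounded
recurrence width in \cite{DS}.

\medskip

We first reduce to $X=Y=\F^d$. Let $\mathsf h:X\to\F^d$ be given by
random polynomials of degree less than $j$. Its values at any $j$ points
are independent and uniform. For a large constant $j$, the Bonferroni
inequalities show that a given point is alone in its fiber with
probability $\gg1$. Hence there are $O(\log q)$ such maps for which
every point of $X$ is alone in some fiber, and similarly maps
$\mathsf h'$ for $Y$. The sum of $K$ over the fibers of
$\mathsf h\times\mathsf h'$ is definable, and it agrees with $K$ at the
points which are alone. So our matrix is made of $O(\log^2q)$
submatrices of definable matrices on $\F^d\times\F^d$.

The identity $1_{P=Q=0}=1_{P=0}+1_{Q=0}-1_{PQ=0}$ reduces us to
$K(x,y)=\#\{z:P(x,y,z)=0\}$. Treating one bit of the input at a time, we
may assume that $f$ takes the values $0$ and $1$. It is then enough to
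find the output modulo $p^s$, where $s=k(d+e)+1$. After applying a power
of $\sigma$ to $P$, we may assume that it is an ordinary polynomial,
except for the last choice of $\sigma$, which we postpone.

Let $W$ be the ring of Witt vectors of $\F$, with Frobenius $\Fr$ and
Teichm\"uller lift $x\mapsto\tilde x$, and lift $P$ to a polynomial
$\widetilde P$ over $W$. For $t\in\Z_p$, the number $(1-t^{s(p-1)})^s$
is congruent modulo $p^s$ to $1$ if $p\mid t$, and to $0$ otherwise.
Take for $t$ the norm of $\widetilde P(\tilde x,\tilde y,\tilde z)$. We
must then compute $\sum_{x,z}f(x)\mathcal P(\tilde x,\tilde y,\tilde z)$
for $s+1$ polynomials
$$
\mathcal P=\prod_{i=0}^{k-1}P_i(x^{p^i},y^{p^i},z^{p^i}),\qquad
P_i=(\Fr^i\widetilde P)^n,\qquad n\le s^2p .
$$
The sum $\sum_z\tilde z^\gamma$ vanishes unless $q-1$ divides $\gamma$,
so only $q^{o(1)}$ exponents $\gamma$ contribute. The moments
$c_\al=\sum_xf(x)\tilde x^\al$, and the values of a polynomial at all
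$\tilde y$, are given by Fourier transforms of length $q-1$ over $W/p^s$
in each coordinate. These reduce to polynomial multiplication by the
identity $ij=\binom{i+j}2-\binom i2-\binom j2$. It remains to compute,
for one $\gamma$, the polynomial
\begin{equation}\label{target}
\sum_\al c_\al\,[x^\al z^\gamma]\mathcal P\ \in\ (W/p^s)[y],
\end{equation}
where the brackets denote a coefficient.

\medskip

{\bf Case I.} Here $s$ is bounded and $n=O(p)$. We may assume
$n\ge p-1$, since $n=0$ is trivial. Homogenize $\widetilde P$ with
respect to $(x,z)$. This gives a form $H$ of some bounded degree $D-1$
in $r$ variables $X=(X_0,x,z)$, with coefficients in $\Z_p[y]$. Put
$H_\ell=(\sum X_i^D)^\ell H^{n-\ell}$. For $\ell<n$ the Leibniz rule
gives
\begin{equation}\label{ode}
(\ell+1)D\,X_i^DH_\ell
=X_i\partial_i(HH_{\ell+1})-(n-\ell)(X_i\partial_iH)H_{\ell+1}.
\end{equation}
For $\al\in\Z^d$, let $v=(v_0,\al,\gamma)\in\Z^r$ have coordinate sum
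$\deg H_\ell+rD$. Let $\mathbf w_\ell(\al)$ be the column of the
coefficients $[X^{v-u}]H_\ell$, where $u\ge0$ has coordinate sum $rD$.
It has bounded length, and $[x^\al z^\gamma]\mathcal P$ is an entry of
$\mathbf w_0(\al)$.

Every such $u$ has a coordinate $u_i\ge D$. Equation \eqref{ode}
expresses $(\ell+1)D[X^{v-u}]H_\ell$ by the coefficients of $H_{\ell+1}$
at the exponents
$$
v-u+De_i-\mu=(v+e_j)-(u-De_i+\mu+e_j),
$$
where $\mu$ is an exponent of $H$, the $e_i$ are the unit vectors, and
$j$ is arbitrary. The last vector in parentheses is non-negative with
sum $rD$. Therefore
\begin{equation}\label{rec}
(\ell+1)D\,\mathbf w_\ell(\al)=M\,\mathbf w_{\ell+1}(\al'),
\end{equation}
where we may take $\al'=\al$, or increase any one coordinate of $\al$ by
$1$. The matrix $M$ depends on these choices, and its entries are
polynomials in $y$ of bounded degree.

Put $\ell_i=d(2^i-1)$. At stage $i$ we write $D^{\ell_i}\ell_i!$ times
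\eqref{target} as $\sum_\al\mathbf r_\al\mathbf w_{\ell_i}(\al)$. Here
$\al$ runs over the points of $2^i\Z^d$ in a box of side $O(p)$, and the
$\mathbf r_\al$ are rows of polynomials of degree $O(2^i)$. To reach the
next stage, use \eqref{rec} exactly $d2^i$ times to round each $\al$ up
to $2^{i+1}\Z^d$, and collect terms. The products of the matrices $M$ do
not depend on $f$ and are built into the circuit. So a stage takes
$O((p/2^i)^d)$ multiplications of polynomials with $O(2^{id})$ terms.

We stop when $\ell_{i+1}>n$. Then boundedly many terms remain, and we
multiply them out. Since $D^nn!$ has bounded valuation, it suffices to
work modulo a bounded power of $p$. The total size is $p^{d+o(1)}$.

\medskip

{\bf Case II.} The $P_i$ have degree at most $L=q^{o(1)}$. Let $\Psi$ be
the $W[y]$-linear operator on Laurent polynomials in $(x,z)$ which sends
$x^{p\al}z^{p\gamma}$ to $x^\al z^\gamma$ and kills the other monomials.
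Put
$$
C_0=z^{-\gamma}\sum_\al c_\al x^{-\al},\qquad
C_{i+1}=\Psi\big(C_i\cdot P_i(x,y^{p^i},z)\big).
$$
The constant term in $(x,z)$ of
$C_i\prod_{j\ge i}P_j(x^{p^{j-i}},y^{p^j},z^{p^{j-i}})$ does not depend
on $i$. So \eqref{target} is the constant term of $C_k$. The exponents
in $C_i$ lie in boxes of side $O(Lq/p^i)$ for $x$, $O(Lp^i)$ for $y$,
and $O(L)$ for $z$. Each of the $k$ steps therefore takes $q^dL^{O(1)}$
ring operations.

Finally, suppose that $\sigma(x)=x^{p^{k'}}$. Then $P$ is a polynomial
in $X=(x,y,z)$ and $X'=X^{p^{k'}}$. At Teichm\"uller points we have
$(X^{p^{k'}},X'^{p^{k'}})=(X',X^p)$. So we can combine the factors $i$
and $i+k'$ of $\mathcal P$, and write it as a product of $k'$ factors of
the same shape in the doubled set of variables. The algorithm above now
takes $p^{2k'd}L^{O(1)}=q^{d+o(1)}$ operations. There are still only
$q^{o(1)}$ pairs of exponents for which $q-1$ divides
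$\gamma+p^{k'}\gamma'$. This proves Proposition \ref{kernel}.

\section{Unipotent groups}\label{unipotent}

In this section we show that the irreducible representations of a
unipotent group can be located by definable elements of its group
algebra. The argument is the usual induction of the orbit method. In
small characteristic it meets Heisenberg groups with no algebraic
polarization, as in the work of Boyarchenko and Drinfeld (see
\cite{Bo}). We give a direct proof, because we need bounded degrees and
we need to include the Suzuki and Ree groups.

We begin with two remarks. First, a polynomial function with boundedly
many values is constant. Indeed, its image under a suitable power of
$\sigma$ is an ordinary polynomial of degree $O(\sqrt q)$, and the
Schwartz--Zippel lemma applies.

Second, a low monomial which equals $x^{p^t}$ as a function of $x$ is
equal to $\sigma^i(x)$ with $|i|$ bounded. To see this, carry digits
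until each $\sigma^i(x)$ occurs fewer than $p$ times, and compare the
expansions of the exponents in base $p$. Hence an additive polynomial
function has the form $\sum a_i\sigma^i(x)$. If it is non-zero, its
kernel is bounded. For $p\to\infty$ the kernel is trivial, and for
constant $p$ it is the solution space of a linear difference equation of
bounded order, with field of constants $\F_p$.

\medskip

Let $j$ be bounded, with $j=1$ if $p\to\infty$. A function
$\F^n\to\Z/p^j$ has a unique expansion $\sum c_m\tilde x^m$, with
$0\le m_i<q$ and $c_m\in W/p^j$. We call it {\em tame} if every monomial
which occurs is, as a function, a $p^t$-th power of a low monomial for
some $t$. Grouping the monomials into Frobenius orbits, and using the
surjectivity of traces, we see that the tame functions are the functions
$\Tr R(\tilde x)$, where $R$ is a $W$-linear combination of low
monomials.

If $g$ is tame, we call $\exp(2\pi ig/p^j)$ a {\em phase}. Phases form a
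group. They are closed under polynomial substitutions, because
$\tilde t$ is congruent modulo $p^j$ to the $p^{j-1}$-th power of any
lift of $t^{1/p^{j-1}}$. In Case II phases are definable, because the
level sets of $\Tr R$ are detected by the equations
$\Fr(v)-v=R(\tilde x)-c$ in Witt vectors of length $j$.

For a function $g$ on $\F$ write $\partial g(u,v)=g(u+v)-g(u)-g(v)$, and
similarly in multiplicative notation.

\begin{lem}\label{cob}
{\em (1)} If $g:\F\to\F$ and $\partial g$ is a polynomial function, then
$g$ is the sum of a polynomial function and an additive function.

{\em (2)} If $\chi:\F\to\C^\times$ and $\partial\chi$ is a phase, then
$\chi$ is a phase.
\end{lem}

\begin{proof}
For $0\le m<q$, the expression $\partial(x^m)$ is homogeneous of degree
$m$, and it is non-zero unless $m$ is a power of $p$. So if such an
$x^m$ occurs in $g$, then some $u^iv^{m-i}$ occurs in $\partial g$.
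Putting $u=v$ shows that $x^m$ is low. This proves (1).

The same argument shows that a function $g:\F\to\Z/p$ with tame
$\partial g$ is tame. For $g:\F\to\Z/p^j$, subtract a tame lift of
$g\bmod p$, divide by $p$, and use induction. It remains to bound the
order of the values of $\chi$. If $\partial\chi$ has values of order
dividing $p^j$, then $\chi^{p^j}$ is a character of $\F$, so
$\chi^{p^{j+1}}=1$. This suffices for constant $p$. If $p\to\infty$,
then $\chi(u)^{-p}=\prod_{t\in\F_p}\partial\chi(u,tu)=1$, since
$\sum_tt^i=0$ for $0\le i<p-1$.
\end{proof}

A {\em polynomial group} of dimension $n$ is a group law on $\F^n$, with
identity $0$, of the form
$$
(xx')_i=x_i+x_i'+\gamma_i(x_1,\dots,x_{i-1},x'_1,\dots,x'_{i-1}),
$$
where the $\gamma_i$ are polynomial functions. The last coordinate axis
$A$ is central, and the quotient by $A$ is a polynomial group.

\begin{lem}\label{hom}
Let $\varphi:Q\to\F$ be a non-zero polynomial homomorphism on a
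polynomial group. After a polynomial change of coordinates which
preserves the form of the group law, $\varphi$ depends only on $x_1$. In
particular $|\varphi(Q)|\gg q$, and $\ker\varphi$ contains the
polynomial group $Q'=\{x_1=0\}$.
\end{lem}

\begin{proof}
We may assume $n\ge2$. If $\varphi(A)=0$, apply induction to $Q/A$.
Otherwise $A\cap\ker\varphi$ is bounded, and it is trivial if
$p\to\infty$. Let $B$ be the plane of the last two coordinates. For
$g\in Q$ and $x\in B$, the elements $[g,x]$ and $x^p$ lie in
$A\cap\ker\varphi$. By our first remark they are trivial. So $B$ is
central and elementary abelian.

The cocycle defining $B$ is then a coboundary, and by Lemma \ref{cob} it
is the coboundary of a polynomial function. Thus $B\simeq\F^2$ by
polynomial maps. The Euclidean algorithm for polynomials in $\sigma$
gives an additive change of coordinates on $\F^2$ after which $\varphi$
vanishes on the second axis. We are back in the first case.
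\end{proof}

For a normalized unitary cocycle $\al$, let $\C^\al[Q]$ be the twisted
group algebra, with basis $u_g$.

\begin{prop}\label{idem}
Let $Q$ be a polynomial group, let $\al$ be a cocycle which is a phase,
and let $\tau$ be an irreducible representation of $\C^\al[Q]$. There
are integers $a,b\ge0$, a phase $\lambda$ and a polynomial map $\iota$
such that the elements
$$
E(s)=q^{-a}\sum_{v\in\F^a}\lambda(s,v)\,u_{\iota(s,v)},\qquad s\in\F^b,
$$
have the following properties.

{\em (1)} The map $\iota(0,\cdot)$ is a bijection onto a subgroup $N$,
the element $e=E(0)$ is the idempotent of a one-dimensional
representation of $\C^\al[N]$, and $\tau(e)\ne0$.

{\em (2)} The $E(s)$ are unitary in $e\,\C^\al[Q]e$. They form a
projective representation of $\F^b$ whose commutator pairing has bounded
radical. If $p\to\infty$ then $b=0$.

{\em (3)} $\dim\tau\gg|Q|\,q^{-a-b/2}$.
\end{prop}

\begin{proof}
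We use induction on the dimension of $Q$. For $g\in Q$ and $v\in A$ we
have
$$
u_gu_vu_g^{-1}=\exp\big(2\pi i\Tr(\varphi(g)v)/p\big)\,u_v
$$
with a homomorphism $\varphi:Q\to\F$. The function $\Tr(\varphi(g)v)$ is
tame, and it contains $g^mv$ whenever $\varphi$ contains $g^m$. By our
second remark, $\varphi$ is a polynomial function.

Suppose that $\varphi(A)=0$. The $u_v$ commute, and we choose a joint
eigenvalue $\chi(v)$ in $\tau$. It is a phase by Lemma \ref{cob}. Put
$e_\chi=q^{-1}\sum\overline{\chi(v)}u_v$. Let $Q'=Q$ if $\varphi=0$, and
otherwise let $Q'\supset A$ come from Lemma \ref{hom} applied to $Q/A$.
The algebra $e_\chi\C^\al[Q']$, with basis $e_\chi u_{(x,0)}$, is a
twisted group algebra of $Q'/A$ whose cocycle is a phase. Apply
induction to an irreducible constituent $\tau'$ of the image of
$\tau(e_\chi)$, and regard the resulting $E(s)$ as elements of
$\C^\al[Q]$. This increases $a$ by $1$. The orbit of $\chi$ under $Q$
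has $|\varphi(Q)|$ elements, so $\dim\tau\gg[Q:Q']\dim\tau'$. This gives
(3).

Suppose that $\varphi(A)\ne0$. Then $p$ is constant, because for $p$ odd
$\Tr(cvv')$ is alternating only if $c=0$. The pairing on $A$ has bounded
radical, so the irreducible representations of $\C^\al[A]$ have
dimension $\gg\sqrt q$. For $Q'$ as in Lemma \ref{hom}, the algebras
$\C^\al[A]$ and $\C^\al[Q']$ commute. Hence $\tau$ contains an
irreducible representation $\tau'$ of the latter with
$\dim\tau\gg\sqrt q\,\dim\tau'$. Take $E'$ for $\tau'$ by induction, and
put $E(s,v)=E'(s)u_v$. This increases $b$ by $1$.
\end{proof}

\section{Characters of groups of Lie type}\label{characters}

Let $G=\bG^F$ run over a sequence of groups of one Lie type, where $\bG$
is simple and simply connected and $F$ is a Steinberg endomorphism. Let
$q_0\to\infty$ be the absolute value of the eigenvalues of $F$ on the
character group. We take $\F=\F_{q_0}$, or $\F=\F_{q_0^2}$ with the last
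choice of $\sigma$ for the Suzuki and Ree groups. If this field has
bounded degree over $\F_p$, we take $\F=\F_p$ instead and restrict
scalars.

In matrix coordinates, $G$ and the groups of points of its $F$-stable
maximal tori are zero sets, with polynomial multiplication. The orders
of $G$ and of the groups of points of all $F$-stable tori are comparable
to integral powers of $q$. We write $|G|\asymp q^n$. By the commutator
relations, a Sylow $p$-subgroup $U$ is a polynomial group in root
coordinates. Every automorphism of $G$ is an inner automorphism times a
word of length $O(\log q)$ in a bounded set $\Phi$. This set consists of
diagonal and graph automorphisms and the $p$-th power field
automorphism, all of which have definable graphs. For these facts see
\cite{GLS}, Chapter 2. We use the theory of the Deligne--Lusztig
characters $R_\bT^\theta$ \cite{DL}, as presented in \cite{DM,GM}.

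In good characteristic the next lemma can be approached through the
generalized Gelfand--Graev representations of Kawanaka \cite{Ka}. We use
instead the symmetry of degrees which underlies Alvis--Curtis duality
\cite{Al}.

\begin{lem}\label{small}
Every irreducible representation $\pi$ of $G$ contains an irreducible
representation $\tau$ of $U$ with $d_\pi\dim\tau\ll|U|$.
\end{lem}

\begin{proof}
The representation $\pi$ occurs in the representation induced from a
cuspidal representation $\rho$ of the Levi quotient $L$ of a parabolic
subgroup $P\supset U$. Let $U_L$ be the image of $U$ in $L$, of order
$q_0^l$. Then $\pi|_U$ contains the inflation of $\rho|_{U_L}$, and
$d_\pi\le[G:P]d_\rho\ll d_\rho|U|/|U_L|$. So it suffices to treat
$\rho$.

The expansion of the regular character in Deligne--Lusztig characters
gives
$$
d_\rho=\frac1{|W_L|}\sum_{w\in W_L}
\Big(\sum_\theta\langle\rho,R^\theta_{\bT_w}\rangle\Big)P_w(q_0),\qquad
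P_w(q_0)=\pm\frac{|L|_{p'}}{|\bT_w^F|},
$$
where $W_L$ is the Weyl group. The inner sums are bounded integers. The
polynomials $P_w$ have degree $l$ and satisfy $x^lP_w(1/x)=\pm P_w(x)$,
with a sign which depends only on the split rank of $\bT_w$. Since
$\rho$ is cuspidal, only tori which lie in no proper $F$-stable
parabolic subgroup contribute, and these have the same split rank.

Thus $d_\rho=D(q_0)$, where $D$ belongs to a fixed finite set of
polynomials and $x^lD(1/x)=\pm D(x)$. If $D$ has degree $i$, it vanishes
to order $l-i$ at $0$. So $d_\rho\ll q_0^i$, while the $p$-part of
$d_\rho$ is $\ll q_0^{l-i}$. The degrees of the constituents of
$\rho|_{U_L}$ are powers of $p$, and the smallest one divides $d_\rho$.
\end{proof}

We next arrange the characters in families. Let $\bT$ run over
representatives of the classes of $F$-stable maximal tori. A character
$\theta$ of $T=\bT^F$ corresponds to an element $s$ of the dual torus
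$\bT^*$. Let $W(s)$ be its stabilizer in the Weyl group, and let $\bZ$
be the identity component of the fixed points of $W(s)$ in $\bT^*$. The
{\em family} of $\theta$ is the coset $s\bZ^F$, regarded as a set of
characters of $T$. There are boundedly many families, and a bounded
power of $s$ lies in $\bZ^F$. Write $|\bZ^F|\asymp q^z$.

The centralizer $\bL^*$ of $\bZ$ is an $F$-stable Levi subgroup with
connected center $\bZ$, and it contains the centralizer of $s$. Let
$\bL\supset\bT$ be its dual. Then $\bZ^F$ corresponds to the characters
of $T$ which are trivial on $T_1=(\bT\cap[\bL,\bL])^F$.

\begin{lem}\label{family}
If $\pi$ occurs in $R_\bT^\theta$, then $\gg q^z$ irreducible characters
agree with that of $\pi$ on the unipotent elements. The irreducible
characters of $G$ have boundedly many restrictions to the unipotent
elements.
\end{lem}

\begin{proof}
We use three facts about Lusztig induction (\cite{DM}, 12.2, 13.25,
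13.30; \cite{GM}, Section 3.3). If $\bL^*$ contains the centralizer of
$s'$, then $\pm R_\bL^\bG$ is a bijection between the Lusztig series of
$s'$ in $\bL^F$ and in $G$. An element $\zeta\in\bZ^F$ defines a linear
character $\hat\zeta$ of $\bL^F$, trivial on unipotent elements, which
carries the series of $s$ to that of $s\zeta$. The values of
$R_\bL^\bG(\rho)$ on unipotent elements depend only on those of $\rho$.

Write $\pi=\pm R_\bL^\bG(\rho)$. The centralizer of $s\zeta$ lies in
$\bL^*$ unless $s\zeta$ is fixed by a Weyl group element $w$ which acts
non-trivially on $\bZ$. For each such $w$ this prescribes the value at
$\zeta$ of a fixed non-trivial algebraic character of $\bZ$. The order
of this character on $\bZ^F$ is its order in $X(\bZ)/(F-1)X(\bZ)$, which
tends to infinity. So $\pm R_\bL^\bG(\rho\hat\zeta)$ is irreducible for
all but $o(q^z)$ elements $\zeta$. Each character arises boundedly
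often, since it determines the Weyl orbit of $s\zeta$. This proves the
first statement.

For the second, note that the restrictions which occur for a given
family are among those of the $\pm R_\bL^\bG(\rho)$, with $\rho$ in one
Lusztig series. These series have bounded size.
\end{proof}

\begin{lem}\label{DL}
For each family there are a definable function $\kappa$ and a set $T_0$
of representatives for $T/T_1$, contained in boundedly many zero sets of
size $O(q^z)$, such that for all $\theta$ in the family
$$
R_\bT^\theta(g)=\sum_{t\in T_0}\theta(t)\,\kappa(t,g).
$$
\end{lem}

\begin{proof}
The character formula of \cite{DL}, Theorem 4.2, can be written
$R_\bT^\theta(g)=\sum_{t\in T}\theta(t)\kappa_0(t,g)$, with
$$
\kappa_0(t,g)=\sum_u\frac{Q_\bT^{\mathbf M}(u)}{|C_{\mathbf M^F}(u)|}\;
\#\{x\in G:\ x^{-1}gx=tu\}.
$$
Here $\mathbf M$ is the connected centralizer of $t$, $Q$ is the Green
function, and $u$ runs over representatives of the unipotent classes of
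$\mathbf M^F$. There are boundedly many pairs $(\mathbf M,u)$, and
$\mathbf M$ is determined by the roots which are trivial on $t$. So
$\kappa_0$ is definable.

The characters of the family have the same restriction $\theta_1$ to
$T_1$, and it has bounded order $m$. Put
$\kappa(t,g)=\sum_{t_1\in T_1}\theta_1(t_1)\kappa_0(tt_1,g)$. This is
definable, because $T_1$ is a union of boundedly many cosets of its
$m$-th powers. Finally, the product of $T_1$ with the group of points of
the connected center of $\bL$ has bounded index in $T$. So $T_0$ can be
chosen in boundedly many cosets of the latter group.
\end{proof}

We can now attach elements of $\C[G]$ to each $\pi$. Apply Proposition
\ref{idem} to the representation $\tau$ of Lemma \ref{small}. This gives
$a$, $b$, $E(s)$ and $e$. Let $\Omega$ be an irreducible constituent of
the projective representation $s\mapsto\pi(E(s))$ on $\pi(e)V_\pi$. Then
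\begin{equation}\label{degree}
\dim\Omega\asymp q^{b/2},\qquad d_\pi\ll q^{a+b/2}.
\end{equation}
These choices depend only on the restriction of the character to the
unipotent elements. There are boundedly many restrictions, permuted by
$\Phi$. We make a choice for one in each orbit, and transport it to the
others by bounded words in $\Phi$. In this way only boundedly many
systems $E$ occur, they are definable in Case II, and $a$, $b$, $\Omega$
and the cocycle of $E$ are constant on the orbits of automorphisms.

If $\pi_1$ is any constituent of $R_\bT^\theta$, then
\begin{equation}\label{rank}
(\rk\pi_1(e))^2\ll q^{n-2a-z}.
\end{equation}
Indeed, $\sum_\pi(\rk\pi(e))^2=\dim e\,\C[G]e$, and by Lemma
\ref{family} the term for $\pi_1$ is repeated $\gg q^z$ times. On the
other hand, $G$ has $O(|G|/|U|^2)$ double cosets of $U$. Each spans a
quotient of the bimodule $\C[U]\otimes\C[U]$, and so contributes at most
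$(|U|/q^a)^2$ to the dimension. This argument applies to the idempotent
of any linear character of a $p$-subgroup of order $q^a$.

\section{Groups of bounded rank}\label{bounded}

For Clifford theory we will need to apply automorphisms on one side of
the transform. If $\phi$ is an automorphism of a finite group $G$, let
$\pi'\simeq\pi\circ\phi^{-1}$, and let $A_\pi:V_\pi\to V_{\pi'}$ be a
unitary map with $A_\pi\pi(g)=\pi'(\phi g)A_\pi$. Put
\begin{equation}\label{twisted}
\FT_{J,\phi}(f)=
\Big(\sqrt{d_\pi/|G|}\;J_{\pi'}A_\pi\,\pi(f)\,J_\pi^*\Big)_\pi .
\end{equation}

\begin{prop}\label{simple}
Let $\delta>0$, and let $G$ be the universal cover of a non-abelian
finite simple group. There is a frame with $m_\pi\le2d_\pi$ such that
$\FT_{J,\phi}$ has cost $|G|^{1+\delta}$ for every automorphism $\phi$.
The implied constants depend only on $\delta$.
\end{prop}

If this were false, there would be a sequence of groups, of order
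tending to infinity, such that no constants work along any subsequence.
By the classification we may assume that the simple groups are of one
Lie type, or alternating, or classical of rank tending to infinity. With
finitely many exceptions, the universal cover of a simple group of Lie
type is $\bG^F$ with $\bG$ simply connected. In this section we treat
the first case, keeping the notation of Section \ref{characters}.

Put $M=\lceil q^{\delta/4}\rceil$ and $Y_c=\F^c\times\{1,\dots,M\}$.

\begin{lem}\label{sample}
Let $c\ge0$ be an integer. Suppose given $q^{O(1)}$ systems
$(v_g)_{g\in G}$ of matrices of size $q^{O(1)}$, each with
$\sum v_gv_g^*=1$ and $\|\sum v_g^*v_g\|\ll q^c$. There is a function
$\xi:Y_c\times G\to[-1,1]$, definable on each copy of $\F^c\times G$,
such that for every system the matrices $r_y=\sum_g\xi(y,g)v_g$ satisfy
$$
\tfrac14|Y_c|\le\sum_{y\in Y_c}r_yr_y^*\le2|Y_c| .
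$$
\end{lem}

\begin{proof}
The function $t\mapsto\#\{u\in\F:u^2+u=t\}-1$ has values in
$\{0,\pm1\}$, mean $0$, and variance $\varsigma\in[2/3,1]$. Let $\xi$ be
its composition with $M$ independent random polynomials of degree less
than $4l$. Any $4l$ values of $\xi$ are independent. Put
$\Delta=(\varsigma|Y_c|)^{-1}\sum r_yr_y^*-1$.

Suppose for a moment that all values of $\xi$ are independent. We call a
probability negligible if it is smaller than every power of $q$. The
matrix Hoeffding inequality \cite{Tr} gives $\|r_y\|^2\le q^c\log^2q$,
except with negligible probability. The matrix Chernoff inequality,
applied after truncation at this bound, then gives
$\|\Delta\|\le M^{-1/4}$, except with negligible probability. Since
always $\|\Delta\|\le q^{O(1)}$, the mean of $\tr\Delta^{2l}$ is
$O(q^CM^{-l/2})$, with $C$ independent of $l$.

This trace is a polynomial of degree $4l$ in the values of $\xi$, so it
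has the same mean for our actual $\xi$. For a large constant $l$,
Markov's inequality gives $\|\Delta\|\le1/2$ for all systems at once.
\end{proof}

We will choose an isometry $w=w_\pi:\C^h\to V_\pi$ and an integer
$a_0\ge0$ with $d_\pi/h\ll q^{a_0}$. By Schur's lemma, the matrices
$v_g=\sqrt{d_\pi/(h|G|)}\,\pi(g)w$ satisfy the hypothesis of Lemma
\ref{sample} with $c=a_0$. So there are elements
$\mu_y=\sum_g\xi(y,g)g$ such that the maps
$$
J^0_\pi:V_\pi\to\C^h\otimes\C^{Y_{a_0}},\qquad
v\mapsto\big(w^*\pi(\mu_y)^*v\big)_y ,
$$
are injective with bounded condition number. We use the same $\mu_y$ for
all $\pi$ with a given $a_0$.

Let $\phi\in\Phi\cup\{1\}$. Identify $V_{\pi'}$ with $V_\pi$ by $A_\pi$,
and write $w'=w_{\pi'}$. Let $E'$ and $e'$ be the images under
$\phi^{-1}$ of the elements attached to $\pi'$. The blocks of
$J^0_{\pi'}\pi(f)J_\pi^{0*}$ are the matrices
\begin{equation}\label{block}
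w'^*\pi(f_{y',y})\,w,\qquad f_{y',y}=\phi^{-1}(\mu_{y'})^*f\mu_y .
\end{equation}
We claim that all of them can be computed at cost $M^3q^{n+o(1)}$.

Assign to each $\pi$ a character $R^\theta=R_\bT^\theta$ in which it
occurs, and regard $R^\theta$ as a linear form on $\C[G]$. Each $\theta$
is used boundedly often. We may restrict attention to the $\pi$ for
which $E$, $E'$, $\Omega$ and the family of $\theta$ are given. Let
$I_\theta$ be the ideal of $\C[G]$ corresponding to the constituents of
$R^\theta$, and put
$$
c=n-2a-b-z .
$$

\medskip

{\bf Case II.} Take $h=\dim\Omega$, and choose $w$ with
$\pi(E(s))w=w\,\Omega(s)$. Then also $\pi(E'(s))w'=w'\Omega(s)$. By
\eqref{degree} we can take $a_0=a$. Since $E$ and $E'$ have the same
cocycle,
$$
\mathcal Q(x)=q^{-b}\sum_sE(s)\,x\,E'(s)^*
$$
is an orthogonal projection of $\C[G]$. On the block of $\pi_1$, its
image is the space of intertwiners from $\pi_1(E')$ to $\pi_1(E)$. All
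irreducible projective representations of $\F^b$ with this cocycle have
dimension $h$. So this space has dimension at most
$\rk\pi_1(e)\rk\pi_1(e')/h^2$, and \eqref{rank} gives
$\dim\mathcal Q(I_\theta)\ll q^c$.

The space $\mathcal Q(I_\theta)$ contains the element which is
$ww'^*/\langle R^\theta,\pi\rangle$ in $\pi$ and zero in the other
representations. In particular $c\ge0$. Apply Lemma \ref{sample} to the
orthogonal projections $v_g$ of the elements $g\in G$ to the spaces
$\mathcal Q(I_\theta)$. We obtain definable elements $\nu_x\in\C[G]$,
for $x\in Y_c$, whose projections span each of these spaces with bounded
condition number. Expanding the element above in these projections, we
find constants $c_{\pi,x}$ of size $q^{O(1)}$ such that
\begin{equation}\label{key}
\tr\big(w'^*\pi(f_{y',y})w\,\Omega(s)\big)
=\sum_{x\in Y_c}c_{\pi,x}\,
R^\theta\big(f_{y',y}\,E(s)\,\mathcal Q(\nu_x)\big).
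\end{equation}

Now consider the map which sends $f$ to the numbers
$\kappa(t,f_{y',y}E(s)\mathcal Q(\nu_x))$, where $\kappa$ comes from
Lemma \ref{DL} and is extended linearly. Its kernel is definable. The
variables $(y',y,s,x,t)$ run over $O(M^3)$ zero sets of size
$O(q^{2a+b+c+z})=O(q^n)$. By Proposition \ref{kernel} this map has cost
$M^3q^{n+o(1)}$. Fourier transforms on $T/T_1$ then give the values of
all $R^\theta$, and \eqref{key} gives the traces.

It remains to recover a matrix $B$ from the numbers $\tr(B\Omega(s))$.
In a suitable basis each $\Omega(s)$ is a scalar times a {\em Weyl
matrix}, that is, the product of a translation and a multiplication by a
character, acting on functions on an $\F_p$-vector space. So these
numbers are given by abelian Fourier transforms of the diagonals of $B$,
and $B$ is recovered at cost $q^b$. This proves the claim.

\medskip

{\bf Case I.} Here $b=0$ and $e=p^{-a}\sum_{u\in N}\zeta^{\ell(u)}u$,
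where $\zeta=\exp(2\pi i/p)$ and $\ell:N\to\F_p$ is a homomorphism,
polynomial in the parameter $v$ of Proposition \ref{idem}. If $\ell=0$,
then $e$ is definable and the preceding argument applies. Otherwise
$a\ge1$. In this case we use all the conjugates
$$
e_j=p^{-a}\sum_{i\in\F_p}\zeta^{ij}N_i,\qquad N_i=\sum_{\ell(u)=i}u ,
$$
because it is the $N_i$ which form a definable family.

For large $p$ the unipotent elements have order dividing $p$. They form
boundedly many classes, so there is a subgroup $\Gamma$ of bounded index
in $\F_p^\times$ such that $u^j$ is conjugate to $u$ for all unipotent
$u$ and all $j\in\Gamma$. For such $j$ we have
$\rk\pi(e_j)=\rk\pi(e)\ne0$. Let $w$ have as columns unit vectors
$w_j\in\pi(e_j)V_\pi$, for $j\in\Gamma$. They are orthogonal, and
$h\asymp p$, so we can take $a_0=a-1$.

The spaces $e_jI_\theta e'_{j'}$ have dimension $\ll q^c$ by
\eqref{rank}. Applying Lemma \ref{sample} to all of them, we obtain as
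before
$$
w'^*_{j'}\pi(f_{y',y})w_j=\sum_{x\in Y_c}c_{\pi,j,j',x}\,
R^\theta\big(f_{y',y}\,e_j\,\nu_x\,e'_{j'}\big).
$$
We compute the numbers $\kappa(t,f_{y',y}N_i\nu_xN'_{i'})$ by
Proposition \ref{kernel}. The variables $(y',y,i,i',x,t)$ again run over
$O(M^3)$ zero sets of size $O(p^{2(a-1)+2+c+z})=O(p^n)$. Fourier
transforms in $(i,i',t)$ finish the proof of the claim.

\medskip

Now rescale each $J^0_\pi$ and apply Lemma \ref{sparse} with $\eta=1$.
Let $J_\pi$ be the polar part of $\Sigma_\pi J_\pi^0$, so that
$m_\pi=2d_\pi$. The map
$$
f\mapsto\Big(\sqrt{d_\pi/|G|}\;
\Sigma_{\pi'}J^0_{\pi'}\,\pi(f)\,J_\pi^{0*}\Sigma_\pi^*\Big)_\pi
$$
has bounded condition number, and its polar part is $\FT_{J,\phi}$. By
Lemma \ref{polar}, $\FT_{J,\phi}$ has cost $|G|^{1+\delta}$ for
$\phi\in\Phi\cup\{1\}$.

Lemma \ref{one side}, applied to $\FT_{J,\phi}\FT_J^*$, shows that left
multiplication by the matrices $J_{\pi'}A_\pi J_\pi^*$ has the same
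cost. These operations can be composed along any word of length
$O(\log q)$ in $\Phi$. For conjugation by $g$, the transform
\eqref{twisted} is $\FT_J(gf)$. This proves Proposition \ref{simple} for
groups of bounded rank.

\section{The other simple groups}\label{other}

Now let $G$ cover an alternating group of degree $n\to\infty$, or a
classical group of rank $n\to\infty$. Here the method of adapted bases
\cite{Cl,MR} suffices, and gives $m_\pi=d_\pi$. We use a chain
$1=H_0\subset\dots\subset H_m=G$, with $m\le n$ and indices at most
$D=|G|^{o(1)}$. We call an element {\em local} if, for some $i$, it lies
in $H_i$ and commutes with $H_{i-3}$ (where $H_i=1$ for $i<0$). The
chain will have two properties.

\begin{itemize}
\item[1)] Every element of $H_j$ is a product of $n^{O(1)}$ local
elements of $H_j$.
\item[2)] Every automorphism is an inner automorphism times one which
preserves all $H_j$.
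\end{itemize}

For alternating groups let $H_j$ be the preimage of $A_j$. The lifts of
the cycles $(i-2,i-1,i)$ are local, and conjugation by $(1,2)$ preserves
the chain.

For classical groups over $\F_q$, fix one node or two adjacent nodes of
the relative Dynkin diagram, stable under the graph automorphisms. Let
$H_j$ be generated by the rank one subgroups of the nodes at distance
less than $j$ from these. The indices are $q^{O(n)}$, while
$\log|G|\asymp n^2\log q$. The elements of the rank one subgroups are
local, so 1) follows from the Bruhat decomposition. Diagonal, field and
graph automorphisms preserve the chain.

Decompose each $V_\pi$ along the chain. It is the sum, over sequences
$(\pi_j)$ of irreducible representations of the $H_j$ ending in $\pi$,
of the spaces
\begin{equation}\label{paths}
\bigotimes_j\operatorname{Hom}_{H_{j-1}}(\pi_{j-1},\pi_j).
\end{equation}
Each factor has dimension at most $D$, and we fix an orthonormal basis
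in each. A local element acts only on the spaces
$\operatorname{Hom}_{H_{i-3}}(\pi_{i-3},\pi_i)$, so its matrix has at
most $D^3$ non-zero entries in each row.

Write $f\in\C[H_j]$ as $\sum xf_x$, with $f_x\in\C[H_{j-1}]$. By 1), the
transform of $f$ is obtained from those of the $f_x$ at cost
$n^{O(1)}D^4|H_j|$. So the transform of $G$ has cost $|G|^{1+o(1)}$. If
$\phi$ preserves the chain, then $A_\pi$ maps each summand \eqref{paths}
to another one, by a tensor product of unitary maps of the factors. Left
multiplication by these matrices has cost $nD|G|$. Inner automorphisms
are treated as before. This completes the proof of Proposition
\ref{simple}.

\section{Clifford theory}\label{clifford}

\begin{prop}\label{all}
For every $\delta>0$, every finite group $G$ has a frame with
$m_\pi\le2^{1/\delta}d_\pi$ such that $\FT_J$ has cost $|G|^{1+\delta}$.
\end{prop}

\begin{proof}
We construct frames recursively for the twisted group algebras
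$\C^\al[H]$ of subquotients of $G$. Frames and transforms are defined
for them by the same formulas. Let $N$ be a minimal normal subgroup of
$H$, and put $B=\C^\al[N]$. For $x\in H$, conjugation by $u_x$ is an
automorphism of $B$. It gives unitary maps
$A_{x,\rho}:V_\rho\to V_{x\rho}$ between irreducible representations of
$B$, and a transform $\FT_x$ as in \eqref{twisted}. We first find a
frame for $B$ such that all $\FT_x$ have cost $|N|\,|G|^\delta$.

Suppose that $N$ is elementary abelian. The radical of the commutator
pairing is normal in $H$, so it is $N$ or $1$. In the first case $B$
becomes $\C[N]$ after rescaling the basis, and the $A_{x,\rho}$ are
scalars. In the second case $B$ has one irreducible representation, in
which the $u_g$ are multiples of Weyl matrices, and its transform has
cost $|N|$. The matrix $A_{x,\rho}$ normalizes the Weyl matrices up to
scalars. Such a unitary matrix is a product of $O(\log^2|N|)$ monomial
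matrices and Fourier transforms in one coordinate \cite{HDD}. So in both
cases $\FT_x$ has cost $|N|$, with $m_\rho=d_\rho$.

Suppose that $N=S^r$ with $S$ non-abelian simple, and let $\widehat S$
be the universal cover. The map from $\widehat S$ to each factor lifts
uniquely to the group of unitary multiples of the $u_g$. The $r$ images
commute, since $\widehat S$ is perfect. So $B$ is a tensor product of
$r$ algebras, each the summand of $\C[\widehat S]$ with some central
character. By uniqueness, $u_x$ permutes the factors through
automorphisms of $\widehat S$. Hence, for a product frame, $\FT_x$ is a
tensor product of $r$ transforms \eqref{twisted}, followed by a
permutation of coordinates.

We apply these one factor at a time. If $|S|\le|G|^\delta$, we use
orthonormal bases and dense matrices. Otherwise $r\le1/\delta$, and we
use Proposition \ref{simple}, noting that
$|\widehat S|\ll|S|\log|S|$. Then $m_\rho\le2^rd_\rho$.

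Now let $O$ be an orbit of $H$ on the irreducible representations of
$B$, and let $I$ be the stabilizer of a base point. Choose $x_\rho$
carrying the base point to $\rho\in O$. By Clifford theory there is a
cocycle $\al'$ on $I/N$ such that the irreducible representations over
$O$ are the spaces $\bigoplus_{\rho\in O}V_\rho\otimes V_\tau$, where
$\tau$ is an irreducible representation of $\C^{\al'}[I/N]$. On the
summand $\rho$, the element $u_x$ acts by
$c(x,\rho)A_{x,\rho}\otimes\tau(x_{x\rho}^{-1}xx_\rho)$, where the
scalars $c(x,\rho)$ have absolute value $1$ and do not depend on $\tau$.

Write $f=\sum u_xf_x$, with $x$ running over representatives of $H/N$
and $f_x\in B$. The block of $f$ from $\rho$ to $\rho'$ is
$$
\sum_{x:\ x\rho=\rho'}c(x,\rho)\,A_{x,\rho}\,\rho(f_x)\otimes
\tau(x_{\rho'}^{-1}xx_\rho).
$$
In this sum $x_{\rho'}^{-1}xx_\rho$ runs once over $I/N$. Take the frame
$\bigoplus_\rho J_\rho\otimes J_\tau$. The transform of $f$ is then
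obtained by computing all $\FT_x(f_x)$, and applying the transform of
$\C^{\al'}[I/N]$ once for each $\rho$, $\rho'$ and each matrix entry.

The recursion has depth at most $\log_2|G|$, and each level is an
isometry. Along any branch the product of the orders $|N|$ is at most
$|G|$. So at most $1/\delta$ simple factors of order greater than
$|G|^\delta$ occur, and $m_\pi\le2^{1/\delta}d_\pi$. Each level
therefore has $O(|G|)$ coordinates and cost $|G|^{1+\delta}$.
\end{proof}

\section{Shortening the frames}\label{shorten}

We now prove Theorem \ref{main}. Take the frame $J$ of Proposition
\ref{all} with $\delta=\ep$. For the representations with
$d_\pi<2/\eta$ we pass to orthonormal bases by ordinary matrix
multiplication, at total cost $|G|/\eta$. For the others, take
$\Sigma_\pi$ from Lemma \ref{sparse} with $\eta/2$ in place of $\eta$,
and let $J'_\pi$ be the polar part of $\Sigma_\pi J_\pi$. It has at most
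$(1+\eta)d_\pi$ rows.

By Lemma \ref{one side}, applied to $\FT_J\FT_J^*$, left multiplication
by the matrices $\Sigma_\pi J_\pi J_\pi^*$ has cost $|G|^{1+\ep}$. Its
polar part is left multiplication by $J'_\pi J_\pi^*$, which has cost
$|G|^{1+\ep}/\eta$ by Lemma \ref{polar}. Applying this on the left, and
its adjoint on the right, turns $\FT_J$ into $\FT_{J'}$. This proves
Theorem \ref{main}.

\medskip

For Theorem \ref{basis} we rotate the image of $J'_\pi$ onto a
coordinate subspace by a block reflector (cf. \cite{SP}). We omit the
index $\pi$. Let $J'$ have $m$ rows, and put $r=m-d\le\eta d$. By the
last paragraph, multiplication by the projections $\Pi=1-J'J'^*$ on
either side has cost $|G|^{1+\ep}/\eta$.

Let $K_0:\C^r\to\C^m$ be the inclusion of the last $r$ coordinates.
Choose an isometry $K$ from $\C^r$ onto the image of $\Pi$ such that
$K_0^*K$ is negative semidefinite. This is possible by the polar
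decomposition. For $Z=K-K_0$ we have $Z^*Z=2Z^*K\ge2$. So the unitary
matrix
$$
R=1-2Z(Z^*Z)^{-1}Z^*
$$
satisfies $RK=K_0$. Hence $RJ'$ maps $V$ onto the first $d$ coordinates,
and defines an orthonormal basis of $V$.

It remains to apply $K$ and $K^*$. Choose $r$ rows of $K$ with the
largest determinant in absolute value. Let $K_1$ be the square matrix
which they form, and let $\iota:\C^r\to\C^m$ be the corresponding
inclusion. By Cramer's rule the entries of $KK_1^{-1}$ have absolute
value at most $1$, so $\|K_1^{-1}\|\le m$. Moreover,
$$
K=\Pi\,\iota\,(K_1^*)^{-1}.
$$
Thus multiplication by $R$ takes boundedly many multiplications by $\Pi$
and products of an $r\times r$ matrix by an $r\times m$ matrix. Such a
product has cost $mr^{\omega-1+\ep}$, since the exponent $\omega$ is the
same over $\mathbb Q$ as over $\C$. As
$\sum d_\pi^\omega\le|G|^{\omega/2}$, the total cost is
$$
|G|^\ep\big(|G|/\eta+\eta^{\omega-1}|G|^{\omega/2}\big).
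$$
For $\eta=|G|^{1/\omega-1/2}$ both terms in parentheses are equal to
$|G|^{3/2-1/\omega}$. This proves Theorem \ref{basis}.

\end{document}
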